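\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\demi}{\tfrac{1}{2}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{A hyperbolic trapped set without spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burq, Guillarmou and Hassell proved Strichartz estimates without loss for hyperbolic trapped sets which satisfy a pressure condition. That condition provides a resonance free strip, and Zworski has conjectured that hyperbolicity alone provides one. We disprove the conjecture for magnetic Schr\"odinger operators. On a four dimensional manifold with conic ends we construct such an operator, with smooth coefficients, whose whole trapped set is uniformly hyperbolic and which has resonances $O(h^\infty)$ close to the real axis. Its Schr\"odinger flow has no local smoothing, and its Strichartz estimates lose a power of the frequency.
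\end{abstract}

\maketitle

On $\rr^d$, Schr\"odinger waves of frequency $h^{-1}$ obey the local smoothing estimate and the Strichartz estimates
\begin{equation}\label{est}
\|\chi e^{it\Delta}u\|_{L^2((0,1);L^2)}\leq Ch^{1/2}\|u\|_{L^2},\qquad
\|e^{it\Delta}u\|_{L^p((0,1);L^q)}\leq C\|u\|_{L^2},
\end{equation}
where $\chi\in C_0^\infty$, $p>2$ and $2/p+d/q=d/2$. On a manifold, their validity depends on the trapped trajectories. A non-degenerate elliptic closed geodesic carries quasimodes with error $O(h^\infty)$ \cite{BL,Ra}, and these destroy both estimates. Unstable trapping is known to be much milder. Burq, Guillarmou and Hassell \cite{BGH} considered manifolds which are negatively curved near the trapped set, and assumed that the topological pressure of the unstable Jacobian satisfies $P(1/2)<0$. Under this condition Nonnenmacher and Zworski \cite{NZ} had found a \emph{spectral gap}: the operator $h^2\Delta$ has no resonances in a strip $\Im\la>-\gamma h$ near a given energy, and local smoothing holds up to a logarithm. It was deduced in \cite{BGH} that the Strichartz estimates suffer no loss.

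The main question left by these works is whether the pressure condition is needed. Zworski \cite[Conjecture 3]{Zw} conjectured that every scattering system with a compact hyperbolic trapped set has a spectral gap. In dimension two this was proved by Bourgain and Dyatlov \cite{BD} for convex co-compact hyperbolic surfaces, by Vacossin \cite{Va} for convex obstacles, and by Tao \cite{Tao} in variable negative curvature. The corresponding Strichartz estimates without loss are due to Huang, Sogge, Tao and Zhang \cite{HSTZ}; see also \cite{Zh}. In higher dimension, the fractal uncertainty principle of Cohen \cite{Co} has led to a gap for hyperbolic manifolds whose limit set contains no circle \cite{Tao}, and there is a similar result for complex hyperbolic manifolds \cite{Cu}.

We show here that hyperbolicity alone implies neither a spectral gap nor any of these consequences.

Let $(M,g)$ be a manifold with conic ends, so that outside a compact set it has the form $([r_0,\infty)\times Y,dr^2+r^2g_Y)$ with $Y$ closed. Let $L\to M$ be a Hermitian line bundle with a unitary connection which, in the ends, is pulled back from $Y$; the magnetic field is then $O(r^{-2})$. For $V\in C_0^\infty(M;\rr)$ and $h=1/N$, $N\in\nn$, the magnetic Schr\"odinger operator is
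\[
P_h=\demi h^2\nabla^*\nabla+V\quad\textrm{on }L^2(M;L^{\otimes N}).
\]
In a local trivialization $\nabla=d-ih^{-1}\mc{A}$, and the classical flow is that of $\demi|\xi-\mc{A}|_g^2+V$. The trapped set $K_E$ is the union of the bounded trajectories of energy $E$. Hyperbolicity always means uniform hyperbolicity, and resonances are defined by complex scaling (see Section \ref{secres}).

\begin{theo}\label{main}
There exist $(M,g,L,V)$ as above, with $\dim M=4$, having the following properties.

(i) For all $E$ in a neighbourhood of $1$, the trapped set $K_E$ is compact and hyperbolic.

(ii) For $h$ in a sequence tending to $0$, there are $E_h\in[1-2h,1+2h]$ and smooth sections $u_h$, supported in a fixed compact set, such that
\[
\|u_h\|_{L^2}=1,\qquad \|(P_h-E_h)u_h\|_{L^2}=O(h^\infty).
\]
Moreover $\|u_h\|_{L^2(\Omega_h)}\geq|\log h|^{-2}$ for a set $\Omega_h$ of volume at most $h^{7/5}$.
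\end{theo}

Along this sequence the operator thus behaves as if it had an elliptic closed orbit, although it has none at these energies.

\begin{theo}\label{cons}
For the same operator and the same sequence of $h$:

(i) $P_h$ has resonances $\la_h=E_h+O(h^\infty)$. In particular there is no spectral gap.

(ii) Let $\rho\in C_0^\infty(\rr)$ equal $1$ near $1$, and let $\chi\in C_0^\infty(M)$ equal $1$ on the supports of the $u_h$. Then $v_h(t)=e^{itP_h/h^2}\rho(P_h)u_h$ satisfies, for all $p\geq 1$, $q>2$ and small $h$,
\[
\|\chi v_h\|_{L^2((0,1);L^2)}=1+O(h^\infty),\qquad
\|\chi v_h\|_{L^p((0,1);L^q)}\geq h^{-\frac43(\frac12-\frac1q)}.
\]
\end{theo}

For the exponents in \eqref{est} this is a loss of at least $2/(3p)$ derivatives. The magnetic field in our example is not exact, and the proof uses this in an essential way (Remark \ref{exact}). We do not decide the conjecture for the Laplace--Beltrami operator, nor whether the pressure condition can be removed from the theorem of \cite{BGH} in negative curvature.\\

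The trapped set of the example is a small perturbation of a torus bundle over a suspended horseshoe. The flow acts on the tori by a cat map, and it expands all other directions much more slowly. For special values of $h$ the quantized cat map has a period of order $|\log h|$, so for the quantum system the torus behaves like a neutral degree of freedom. We couple it to the slow directions through a potential which is small in $C^\infty$. The classical flow stays hyperbolic, by structural stability. But the linear map which governs Gaussian beams along a certain closed orbit, of length about $|\log h|$, becomes elliptic.

Several ingredients are classical. Periodicity of quantum cat maps goes back to Hannay and Berry \cite{HB}. The short periods were pointed out by Bonechi and De Bi\`evre \cite{BDB}, and Faure, Nonnenmacher and De Bi\`evre \cite{FND} used them to build scarred eigenfunctions. Magnetic flows on Sol manifolds were studied by Butler and Paternain \cite{BP}. The closest negative results known to us are the failure of the fractal uncertainty principle for orthogonal lines \cite[Example 6.1]{Dy}, and the eigenfunctions of quantum maps concentrating on invariant subtori found by Kelmer \cite{Ke}. Neither concerns a scattering problem, and the mechanism used here is different.

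Section 1 describes the classical system and Section 2 the quantum period. Theorem \ref{main} is proved in Section 3 and Theorem \ref{cons} in Section 4.

\section{A magnetic flow with hyperbolic trapped set}

\subsection{A horseshoe}
Fix $U\in C_0^\infty((-2,2);\rr)$ such that $F:=-U'$ equals $\frac12-2w-200w^2$ on $[-1,1]$. We need a smooth version of the horseshoe of the H\'enon map \cite{DN}.

\begin{lem}\label{horse}
There is a smooth $1$-periodic function $\kappa\geq0$ such that

(i) every continuous $W:\rr\to[-1,1]$ with $W''\leq\kappa F(W)$ in the sense of distributions satisfies $|W|\leq 3/4$;

(ii) the solutions $W:\rr\to[-1,1]$ of $W''=\kappa F(W)$ form a locally maximal hyperbolic set for the period map, conjugate to the shift on $\{+,-\}^{\zz}$.
\end{lem}

\begin{proof}
Take first $\kappa=\sum_{j\in\zz}\delta_j$, and put $w_j=W(j)$. In (i), $W$ is concave between integers, and
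\[
w_{j+1}-w_j\leq W'(j+)\leq W'(j-)+F(w_j)\leq w_j-w_{j-1}+F(w_j).
\]
Hence $w_{j+1}+w_{j-1}\leq\frac12-200w_j^2$. The number $m=\sup|w_j|$ satisfies $200m^2\leq\frac12+2m$, so $m\leq0.06$. As $F\leq 0.51$ on $[-1,1]$, we get $W'(j+)\leq0.63$ and $|W|<0.7$.

In (ii) we have $w_j=\omega_j\big((\frac12-w_{j+1}-w_{j-1})/200\big)^{1/2}$ with $\omega_j=\pm$. For each sequence $\omega$ the right side is a contraction of $[-0.06,0.06]^\zz$, which gives the conjugacy. The linearized equation is $y_{j+1}+y_{j-1}=-400w_jy_j$ with $|400w_j|>17$, and it is hyperbolic by the cone criterion.

Now mollify $\sum\delta_j$ at a scale tending to $0$. The functions in (i) are uniformly Lipschitz, since they are bounded and $W''\leq\kappa$. Locally uniform limits of their integer translates satisfy the inequality for $\sum\delta_j$, so (i) holds at a small enough scale. Likewise the solutions in (ii) approach those just described. The maps from time $-1/2$ to time $1/2$ converge in $C^1_{\rm loc}$, so (ii) follows from the structural stability of locally maximal hyperbolic sets \cite{KH}.
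\end{proof}

\subsection{The operator}
Let $e^{\pm\ell}$, $\ell>0$, be the eigenvalues of $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and from now on write $\delta_s={\rm diag}(e^{-s},e^s)$. Fix a lattice $\Lambda\subset\rr^2$ of covolume $4\pi$ with a basis in which $\delta_\ell$ has matrix $A$. The construction depends on a small $\mu>0$ and on $Z\in\ell\nn$ with $Z\geq\mu^{-8}$. Constants in this section depend on neither.

Let $\Sigma$ be the quotient of $\rr^2_x\times\rr_z$ by $\Lambda$ and by $(x,z)\mapsto(\delta_Zx,z+Z)$. We set
\[
M=\Sigma\times\rr_w,\qquad g=dw^2+f(w)^2\big(dz^2+e^{2z}dx_1^2+e^{-2z}dx_2^2\big),
\]
where $f$ is smooth, $f=1$ on $[-2,4]$, $f'<0$ for $w<-2$, $f'>0$ for $w>4$, and $f=|w|$ for $|w|\geq5$. With $\sigma(n,x)=n_1x_2-n_2x_1$, define
\[
\mc{T}_nu(x)=e^{i\sigma(n,x)/2h}u(x-n),\qquad R_su(x)=u(\delta_{-s}x).
\]
Then $\mc{T}_n\mc{T}_{n'}=e^{i\sigma(n,n')/2h}\mc{T}_{n+n'}$, and the phase is $1$ for $n,n'\in\Lambda$. The sections of $L^{\otimes N}$ are by definition the functions $u(x,z,w)$ on $\rr^4$ with
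\[
\mc{T}_nu=u\quad(n\in\Lambda),\qquad u(\cdot,z+Z,w)=R_Zu(\cdot,z,w).
\]
Fix $\chi\in C_0^\infty((-2,2);[0,1])$ with $\chi^{-1}(1)=[-1,1]$. The connection is given by
\[
\mc{A}=\demi(x_1dx_2-x_2dx_1)+a(w)dz,\qquad a(w)=\mu^2\int_0^w\chi .
\]
Writing $D=-i\pl$, $\Pi_1=hD_{x_1}+x_2/2$ and $\Pi_2=hD_{x_2}-x_1/2$, we have for $-2\leq w\leq4$
\begin{equation}\label{P}
P_h=\demi\big(e^{-2z}\Pi_1^2+e^{2z}\Pi_2^2+(hD_z-a(w))^2+(hD_w)^2\big)+V.
\end{equation}

Let $\nu_0(w)=1+\mu^2(3-w)$. Choose a smooth $V_0(w)$ supported in $[-3,5]$ such that $V_0=1-\nu_0^2/2$ on $[-2,2]$ and
\[
V_0'>0\textrm{ on }(-3,4),\quad V_0'\geq\mu^2\textrm{ on }[-2,3],\quad V_0>2\textrm{ on }[3,4],\quad V_0'<0\textrm{ on }(4,5).
\]
The potential of Theorem \ref{main} will be a small perturbation of
\[
V_\flat=V_0(w)+Z^{-2}\kappa(z/Z)U(w).
\]
The force $-V_0'$ pushes particles towards $w=-\infty$. The Lorentz force balances it only for particles in $|w|\leq1$ which move in the $z$ direction at full speed. This is what allows us to determine the trapped set completely.

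\subsection{The trapped set}
We use the same letters for $\Pi_1,\Pi_2$ and their symbols, and put $v_1=e^{-z}\Pi_1$, $v_2=e^z\Pi_2$, $\nu=\dot z$, $\eta=\dot w$. For $V=V_\flat$ and $-2\leq w\leq 4$, Hamilton's equations are
\begin{equation}\label{ham}
\begin{aligned}
\dot v_1&=-\nu v_1+v_2, &\dot\nu&=v_1^2-v_2^2-\mu^2\chi\eta-\pl_zV_\flat,\\
\dot v_2&=\nu v_2-v_1, &\dot\eta&=\mu^2\chi\nu-\pl_wV_\flat,
\end{aligned}
\end{equation}
and the \emph{guiding centre} $X=(x_1+\Pi_2,\,x_2-\Pi_1)$ is constant on the universal cover.

\begin{prop}\label{class}
The following holds for $\mu$ small enough.

(i) For $V=V_\flat$, the trapped trajectories of energy $1$ are the curves $x={\rm const}$, $w=w_\omega(z)$, where $\omega\in\{+,-\}^\zz$. Along them
\begin{equation}\label{onK}
v_1=v_2=0,\quad |w|\leq4/5,\quad\eta=O(Z^{-1}),\quad\nu=\nu_0(w)+O(Z^{-2}).
\end{equation}
The $w_\omega$ are distinct solutions of one second order differential equation. They depend continuously on $\omega$ in $C^\infty_{\rm loc}$, and shifting $\omega$ translates $w_\omega$ by $Z$.

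(ii) If $V-V_\flat$ is supported in $|w|\leq1$ and small enough in $C^2$, and $E$ is close enough to $1$, then $K_E$ is compact and hyperbolic.
\end{prop}

\begin{proof}
In $w<-2$ and in $w>4$ we have $\ddot w=(f'/f)(2E-2V_0-\eta^2)-V_0'$. This is $\leq0$ in the first region and $\geq0$ in the second, strictly so when $\eta=0$. A trajectory which meets either region is therefore unbounded. As $3\leq w\leq4$ is classically forbidden, trapped trajectories stay in $-2\leq w\leq3$. This applies to the potentials in (ii) as well.

Let $V=V_\flat$ and $E=1$. Along a trapped trajectory,
\begin{equation}\label{wdd}
\ddot w=-\mu^2G+Z^{-2}\kappa(z/Z)F(w),\qquad G:=\mu^{-2}V_0'-\chi\nu .
\end{equation}
We have $G\geq1$ for $w\geq2$. For $|w|\leq2$ we have $G=(1-\chi)\nu_0+\chi(\nu_0-\nu)$, and $\nu\leq\nu_0+CZ^{-2}$ by conservation of energy. So $\ddot w\leq CZ^{-2}$ at all times, and since $w$ is bounded it follows that $|\eta|\leq C/Z$. Integrating \eqref{wdd} over any time interval of length $Z$ gives
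\[
\int\big(1-\chi+\chi|\nu_0-\nu|\big)\,dt\leq CZ^{-1}\mu^{-2}\leq C\mu^6 .
\]
The integrand is uniformly Lipschitz by \eqref{ham}, hence it is $O(\mu^3)$ everywhere. Thus $w$ stays within $o(1)$ of $[-1,1]$ as $\mu\to0$, and $\nu\geq1+\mu^2/2$. Consequently
\begin{equation}\label{lyap}
\frac{d}{dt}(v_2^2-v_1^2)=2\nu(v_1^2+v_2^2)-4v_1v_2\geq\mu^2(v_1^2+v_2^2).
\end{equation}
The bounded function $v_2^2-v_1^2$ must then vanish identically, and so must $v_1$ and $v_2$. Conservation of energy now reads $\nu_0^2-\nu^2=\eta^2+2Z^{-2}\kappa U=O(Z^{-2})$.

Let $W(s)$ be the value of $w$ when $z=Zs$. Then $W'=Z\eta/\nu$ is bounded, and \eqref{ham} gives
\begin{equation}\label{W}
W''=-Z^2\mu^2(1-\chi)\nu_0\nu^{-2}+\kappa(s)F(W)+O(\mu^2).
\end{equation}
As $\mu\to0$, any limit of integer translates of such functions satisfies the hypothesis of Lemma \ref{horse}(i). Hence $|w|\leq4/5$ for small $\mu$, which completes \eqref{onK}.

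The submanifold $\{v_1=v_2=0\}$ is invariant. On it, for $\nu>0$, $|W|\leq1$ and bounded $W'$, the first term on the right of \eqref{W} vanishes. The error is a smooth function of $(s,W,W')$, periodic in $s$, which is $O(\mu^2)$ with all its derivatives. Lemma \ref{horse}(ii) and structural stability give the rest of (i).

Consider the Poincar\'e map of the section $z\in Z\zz$. In the coordinates $(w,\eta)$, $(v_1,v_2)$ and $\delta_{-z}X$, its differential on the trapped set is block diagonal. The first block is hyperbolic by what precedes, the second is hyperbolic by \eqref{lyap}, and the third is $\delta_{-Z}$. So $K_1$ is hyperbolic. In (ii), $K_E$ lies in a fixed compact set, hence in any prescribed neighbourhood of this $K_1$ once the perturbation is small. Hyperbolicity persists there, by the cone criterion \cite{KH}.
\end{proof}

\section{Short quantum periods}

The operators $X_1=x_1+\Pi_2$ and $X_2=x_2-\Pi_1$ commute with $\Pi_1,\Pi_2$, and
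\[
[\Pi_1,\Pi_2]=ih,\qquad[X_1,X_2]=-ih,\qquad\mc{T}_n=e^{i\sigma(n,X)/h}.
\]
Write $D_j=D_{y_j}$. There is a metaplectic operator $\mc{U}:L^2(\rr^2_y)\to L^2(\rr^2_x)$ which conjugates $(X_1,X_2,\Pi_1,\Pi_2)$ to $h^{1/2}(D_1,y_1,y_2,D_2)$. Define
\[
\mc{U}(s,z)\psi=\mc{U}\big[e^{-(s+z)/2}\psi(e^{-s}y_1,e^{-z}y_2)\big],\qquad \tx=\delta_{-z}x=(e^zx_1,e^{-z}x_2).
\]
The coordinates $\tx$ are orthonormal on the fibre at height $z$. With $r=z-s$, the conjugation $B\mapsto\mc{U}(s,z)^{-1}B\,\mc{U}(s,z)$ acts as follows:
\begin{equation}\label{conj}
\begin{gathered}
e^{-z}\Pi_1\mapsto h^{1/2}y_2,\qquad e^z\Pi_2\mapsto h^{1/2}D_2,\qquad
D_z\mapsto D_z-\mathsf{d},\\
\tx_1\mapsto h^{1/2}(e^rD_1-D_2),\qquad \tx_2\mapsto h^{1/2}(e^{-r}y_1+y_2),
\end{gathered}
\end{equation}
where $\mathsf{d}=\demi(y_2D_2+D_2y_2)$. Also $R_s\,\mc{U}(0,z)=\mc{U}(s,z+s)$ up to a phase independent of $z$. Indeed, for $z=0$ the two sides act in the same way on $X$ and $\Pi$.

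Functions on $\rr^2$ give sections over the torus through $\Theta=\sum_{n\in\Lambda}\mc{T}_n$. This operator commutes with $\Pi_1$, $\Pi_2$, $R_\ell$ and with $\Lambda$-periodic functions. The lattices $\delta_{-z}\Lambda$ form a compact family, so by Cauchy--Schwarz
\begin{equation}\label{theta}
\|\Theta u\|_{L^2(\rr^2/\Lambda)}\leq C\|(1+|\tx|^2)u\|_{L^2(\rr^2)}\quad\textrm{for every }z.
\end{equation}
Moreover $\|\Theta u\|^2=\sum_n\langle\mc{T}_nu,u\rangle$, and $\mc{U}^{-1}\mc{T}_n\mc{U}$ acts on $y_1$ alone. Therefore
\begin{equation}\label{indep}
\|\Theta\,\mc{U}(0,z)\psi\|_{L^2(\rr^2/\Lambda)}\textrm{ does not depend on }z.
\end{equation}

The integers $n_k=\sinh(k\ell)/\sinh\ell$ satisfy $n_{k+1}=3n_k-n_{k-1}$, and $4$ divides $n_k$ when $3$ divides $k$. For $k\in3(Z/\ell)\nn$ we set
\[
N=h^{-1}=n_k/4,\qquad\tau=2k\ell=2|\log h|+O(1),
\]
and we call these values of $h$ \emph{special}. Note that $\tau\in Z\nn$. From the identity $A^{2k}-I=n_kA^k(A-A^{-1})$ we get
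\begin{equation}\label{cong}
(\delta_\tau-I)\Lambda\subset4N\Lambda .
\end{equation}
The next lemma is the periodicity of \cite{HB,BDB}, in the form that we need.

\begin{lem}\label{period}
For special $h$ there is $c$ with $|c|=1$ such that, on Schwartz functions,
\[
\Theta\,\mc{U}(j\tau,z)=c^j\,\Theta\,\mc{U}(0,z)\qquad(j\in\zz,\ z\in\rr).
\]
\end{lem}

\begin{proof}
Let $\mc{D}=\mc{U}(\tau,0)\mc{U}^{-1}$. We have to show that $\Theta\mc{D}=c\,\Theta$. After conjugation by $\mc{U}$, the operators $\mc{D}$ and $\mc{T}_n$ act on $y_1$ alone, so we regard them as operators on $\mc{S}'(\rr)$. Since $\mc{D}\mc{T}_n\mc{D}^{-1}=\mc{T}_{\delta_\tau n}$, the operator $\mc{D}$ commutes with $\Theta$. It also preserves the space $\mc{H}$ of $\Lambda$-invariant distributions, which contains the range of $\Theta$.

After a metaplectic change of variables, a basis of $\Lambda$ acts by the unit translation and by multiplication by $e^{4\pi iNy}$. Thus $\mc{H}$ is spanned by $2N$ Dirac combs. The $\mc{T}_m$ with $m\in\Lambda/2N$ include the clock and shift matrices on $\mc{H}$, and so act irreducibly. For such $m$, \eqref{cong} gives $\delta_\tau m=m+n$ with $n\in2\Lambda$. Then $N\sigma(m,n)/2\in2\pi\zz$, so $\mc{T}_{\delta_\tau m}=\mc{T}_m$ on $\mc{H}$. By Schur's lemma $\mc{D}$ is a scalar $c$ on $\mc{H}$. Finally $\mc{D}$ preserves the nonzero Hermitian form $\langle\Theta u,u'\rangle$ and multiplies it by $|c|^2$.
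\end{proof}

\section{Gaussian beams on hyperbolic orbits}

\subsection{Strategy of the proof}
We shall build a Gaussian beam along a closed orbit whose length is a fixed multiple of $\tau$. By \eqref{conj} and Lemma \ref{period}, a potential which the beam meets at $z=j\tau+r$ sees the guiding centre through $e^rD_1$ and $e^{-r}y_1$, \emph{whatever $j$ is}. For large $r>0$, a tiny potential can therefore couple $D_1$ strongly to the slow variables. For large $r<0$ it can do the same with $y_1$. Alternating the two operations in successive periods, we can give the beam any monodromy we like.

The potential is a function on $M$, so we first need places which the orbit visits only once. For $i\geq1$ let $\omega^i$ be the sequence with signs $+$ exactly at $0$ and $i$. Let $\mc{X}$ be the set of sequences with at most two signs $+$. It is countable, compact and shift invariant, and each $\omega^i$ is isolated in it. By Proposition \ref{class}(i), the graphs over $[0,Z]$ of the $w_\omega$ with $\omega\in\mc{X}\setminus\{\omega^i\}$ form a compact set, which meets the graph of $w_{\omega^i}$ in countably many points. Hence there is a closed rectangle
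\[
O_i\subset(0,Z)_z\times(-1,1)_w,
\]
centred on the graph of $w_{\omega^i}$, which misses all these other graphs. We also denote by $O_i$ its preimage in $M$. Theorem \ref{main} follows by iterating the next statement.

\begin{prop}\label{step}
There is an integer $m$ such that the following holds for $\mu$ small enough. Let $b\geq0$ and $J\geq1$ be integers, and let $V'$ be a smooth real function supported in $O_1\cup\dots\cup O_b$. For all small special $h$ there are a smooth real function $V''$ supported in $O_{b+1}\cup\dots\cup O_{b+m}$, a number $E\in[1-2h,1+2h]$ and a smooth section $u$ supported in $|w|\leq1$, such that $V''\to0$ in $C^\infty$ as $h\to0$ and, for $V=V_\flat+V'+V''$,
\[
\|u\|=1,\qquad\|(P_h-E)u\|\leq h^{2J/5}.
\]
Moreover $\|u\|_{L^2(\Omega)}\geq|\log h|^{-2}$ for a set $\Omega$ of volume at most $h^{7/5}$.
\end{prop}

In its proof, constants $C$ may depend on $\mu,Z,b,J$, but not on $h$.

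\subsection{A factorization lemma}
Let $(y_j,\xi_j)$, $j=1,2,3$, be coordinates on $T^*\rr^3$, and identify $\mathfrak{sp}(6,\rr)$ with the quadratic forms. Let $G_\pm\subset{\rm Sp}(6,\rr)$ be the unipotent Heisenberg groups with Lie algebras
\[
\mathfrak{g}_+=\{\xi_1(c\,\xi_1+l)\},\qquad\mathfrak{g}_-=\{y_1(c\,y_1+l)\},
\]
where $c\in\rr$ and $l$ is a linear form in $(y_2,\xi_2,y_3,\xi_3)$.

\begin{lem}\label{factor}
There are absolute constants $m,C$ such that every $B\in{\rm Sp}(6,\rr)$ is a product $g_m\cdots g_1$, with $g_i\in G_+$ for even $i$, $g_i\in G_-$ for odd $i$, and $\|g_i\|\leq C\|B\|$.
\end{lem}

\begin{proof}
The brackets $\{\xi_1^2,y_1^2\}$ and $\{\xi_1l,y_1l'\}$ produce $y_1\xi_1$ and all products $ll'$, so $G_+$ and $G_-$ generate the group. Let $K_j$ be the compact set of products of $j$ elements of $G_+\cup G_-$ of norm at most $j$. By Baire's theorem some $K_j$ has an interior point. Hence every compact set lies in some $K_j$. By the Cartan decomposition, and since the three coordinate planes are conjugate under ${\rm U}(3)$, it remains to treat a dilation of the $(y_1,\xi_1)$ plane. For this we write
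\[
\begin{pmatrix}t&0\\0&1/t\end{pmatrix}=
\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-1/t&1\end{pmatrix}
\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Inserting identity factors makes the product alternate.
\end{proof}

\subsection{The closed orbit and the reduced operator}
With $m$ from Lemma \ref{factor}, put
\[
\Gamma=h^{-1/100},\qquad T=(m+1)\tau .
\]
For $1\leq i\leq m$, let $p_i$ be an integer nearest to $(i\tau+(-1)^i\log\Gamma)/Z$. Let $\omega$ be the sequence of period $T/Z$ whose signs $+$ within one period are at $p_i$ and $p_i+b+i$. We write $w_*=w_\omega$, and $\eta_*(z),\nu(z)$ for the values of $\eta,\nu$ on this orbit. These functions are $T$-periodic, and they and their derivatives are bounded uniformly in $h$.

The gaps between the $p_i$ tend to infinity. So on any fixed window, for small $h$, each shift of $\omega$ agrees with a shift of one of $\omega^{b+1},\dots,\omega^{b+m}$. It follows that the curve $w=w_*(z)$, with $z$ taken modulo $Z$, stays at a distance bounded below from $O_1,\dots,O_b$. The same holds for $O_{b+i}$, except for one passage per period. During that passage $w_*(\cdot+p_iZ)\to w_{\omega^{b+i}}$ in $C^\infty$. Choose an interval $I_i\subset(p_iZ,p_iZ+Z)$, with $I_i-p_iZ$ independent of $h$, over which the curve stays in a fixed compact subset of the interior of $O_{b+i}$. On $I_i$,
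\begin{equation}\label{r}
r:=z-i\tau=(-1)^i\log\Gamma+O(1).
\end{equation}

Let $\Phi=\Phi_0(z)+\eta_*(z)(w-w_*(z))$, where $\Phi_0'=\nu+a(w_*)+\eta_*w_*'$. To a smooth function $\psi(z)$ with values in $\mc{S}(\rr^3_y)$ we associate
\begin{equation}\label{ansatz}
(\mc{I}\psi)(\cdot,z,w)=h^{-1/4}\nu^{-1/2}e^{i\Phi/h}\,\Theta\,\mc{U}(0,z)\Big[\psi(z)\big|_{y_3=h^{-1/2}(w-w_*(z))}\Big].
\end{equation}
By Lemma \ref{period}, $R_T\Theta\,\mc{U}(0,z)$ and $\Theta\,\mc{U}(0,z+T)$ differ by a constant phase. Hence there is $c_*$, with $|c_*|=1$, such that the condition
\begin{equation}\label{twist}
\psi(z+T)=c_*\psi(z)
\end{equation}
makes $\mc{I}\psi$ a section over the cyclic cover of $M$ of degree $T/Z$.

Let $P_\flat$ be the operator with potential $V_\flat$. In $|w|\leq1$ we have $a(w)=\mu^2w$. There \eqref{P} and \eqref{conj} give $(P_\flat-1)\mc{I}=\mc{I}\,\nu^{1/2}\mc{P}\nu^{-1/2}$, where
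\[
\begin{aligned}
\mc{P}={}&\demi\big(\nu+h^{1/2}\mathsf{l}+h(D_z-\mathsf{d})\big)^2+\demi(\eta_*+h^{1/2}D_3)^2\\
&+\demi h(y_2^2+D_2^2)+V_\flat(z,w_*+h^{1/2}y_3)-1
\end{aligned}
\]
and $\mathsf{l}=(\eta_*'-\mu^2)y_3-w_*'D_3$. Expand in powers of $h^{1/2}$. The constant term vanishes because the energy is $1$. The coefficient of $h^{1/2}$ is $\nu\mathsf{l}+\eta_*D_3+y_3\pl_wV_\flat$, which vanishes by \eqref{ham}. Since $\demi(\nu D_z+D_z\nu)=\nu^{1/2}D_z\nu^{1/2}$, we obtain
\begin{equation}\label{expand}
\nu^{1/2}\mc{P}\nu^{-1/2}=h\nu\Big(D_z+Q_0+\sum_{j=1}^{J+1}h^{j/2}\mc{R}_j\Big)+O\big(|w-w_*|^{J+4}\big).
\end{equation}
The last term is a multiplication operator, and
\[
Q_0=-\mathsf{d}+\frac{1}{2\nu}\big(y_2^2+D_2^2+\mathsf{l}^2+D_3^2+y_3^2\,\pl_w^2V_\flat(z,w_*)\big).
\]
Each $\mc{R}_j$ is a polynomial in $(y,D_y,D_z)$ of degree at most $j+2$, where $D_z$ counts as degree $2$. Its coefficients are $T$-periodic in $z$, and bounded with all their derivatives.

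We identify quadratic operators with their Weyl symbols. Let $S_0(z,z')$ be the Hamiltonian flow of $Q_0$ from time $z'$ to time $z$. It is the identity on $(y_1,\xi_1)$, and it acts separately on the other two planes. On the second plane,
\[
(y_2+\xi_2)'=(1+\nu^{-1})(\xi_2-y_2),\qquad(\xi_2-y_2)'=(1-\nu^{-1})(y_2+\xi_2).
\]
By \eqref{ham} and \eqref{onK}, the functions $\nu-1$, $w_*'$, $\eta_*'$ and $\pl_w^2V_\flat$ are $O(\mu^2)$, with constants independent of $\mu$, $Z$ and $b$. So both $(\alpha,\beta)=(y_2+\xi_2,\xi_2-y_2)$ and $(\alpha,\beta)=(y_3,\xi_3)$ solve systems of the form
\[
\alpha'=O(\mu^2)\alpha+O(1)\beta,\qquad\beta'=O(\mu^2)\alpha+O(\mu^2)\beta.
\]
The norm $\mu|\alpha|+|\beta|$ then grows at rate $O(\mu)$, and
\begin{equation}\label{slow}
\|S_0(z,z')\|\leq Ch^{-C_0\mu}\qquad(0\leq z,z'\leq T),
\end{equation}
with $C_0$ independent of $\mu,Z,b,J$.

\subsection{An elliptic monodromy}
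For $z\in I_i$, and real functions $c_1,c_2,c_3\in C_0^\infty(I_i)$ to be chosen for each $i$, put
\[
q_i=\begin{cases}
\nu\,e^{-r}\tx_1\big(c_1e^{-r}\tx_1+c_2\tx_2+c_3(w-w_*)\big),&i\textrm{ even},\\
\nu\,e^{r}\tx_2\big(c_1e^{r}\tx_2-c_2\tx_1+c_3(w-w_*)\big),&i\textrm{ odd}.
\end{cases}
\]
Multiply $q_i$ by fixed cutoffs, equal to $1$ near $\tx=0$ and near the arc $w=w_*(z)$. Periodizing the result gives a smooth function $V_i$ on $M$, supported in $O_{b+i}$. We set $V''=\sum_iV_i$.

Using \eqref{conj} with $s=i\tau$, define the real quadratic operator $Q_i(z)$ by
\[
\mc{U}(i\tau,z)^{-1}q_i\,\mc{U}(i\tau,z)=h\nu Q_i(z).
\]
By \eqref{r}, the coefficients of $Q_i-Q_i^\sharp$ are $O(\Gamma^{-1}\max|c_k|)$, where
\[
Q_i^\sharp=\begin{cases}
\xi_1(c_1\xi_1+c_2y_2+c_3y_3)\in\mathfrak{g}_+,&i\textrm{ even},\\
y_1(c_1y_1+c_2\xi_2+c_3y_3)\in\mathfrak{g}_-,&i\textrm{ odd}.
\end{cases}
\]
Extend $Q=Q_0+\sum_iQ_i$ to a $T$-periodic function of $z$, and let $S(z,z')$ be its flow. Let $\mc{E}$ be the rotation of the three coordinate planes by fixed angles which, together with $\pi$, are rationally independent.

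\begin{lem}\label{ell}
If $\mu$ is small enough, independently of $b$ and $J$, the functions $c_k$ can be chosen so that

(i) each $c_k$, and each of its derivatives, is $O(\Gamma^{1/10})$;

(ii) $\|S(z,z')\|\leq C\Gamma^{1/10}$ for $0\leq z,z'\leq T$, and $S(T,0)\to\mc{E}$ as $h\to0$.

\noindent In particular $V''=O(\Gamma^{-9/10})$ in $C^\infty$.
\end{lem}

\begin{proof}
Factor $S_0(T,0)^{-1}\mc{E}=g_m\cdots g_1$ by Lemma \ref{factor}. Let $z_i$ be the left endpoint of $I_i$, and let $S^\sharp$ be the flow of $Q_0+\sum Q_i^\sharp$. On $I_i$ we can write $S^\sharp(z,z_i)=S_0(z,z_i)\gamma_i(z)$, where $\gamma_i$ is generated by $Q_i^\sharp(z)\circ S_0(z,z_i)$. Suppose that, at the right endpoint of each $I_i$,
\begin{equation}\label{target}
\gamma_i=S_0(z_i,0)\,g_i\,S_0(z_i,0)^{-1}.
\end{equation}
Then $S^\sharp(T,0)=S_0(T,0)g_m\cdots g_1=\mc{E}$. Note that the right side of \eqref{target} lies in the same group $G_\pm$ as $g_i$.

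Let $i$ be even. The generator of $\gamma_i$ is $\xi_1(c_1\xi_1+l_z)$, with $l_z=(c_2y_2+c_3y_3)\circ S_0(z,z_i)$. Since $\mathfrak{g}_+$ is a Heisenberg algebra with centre $\rr\xi_1^2$, the final value of $\gamma_i$ is the exponential of
\[
\xi_1\int l_z\,dz+\xi_1^2\Big(\int c_1\,dz+B(c_2,c_3)\Big),
\]
where $B$ is a bounded quadratic form. By the equations of the flow, the linear form $y_2\circ S_0(z,z_i)$ and its $z$-derivative are independent at $z_i$. The same is true with $y_3$ or $\xi_2$ in place of $y_2$. As the coefficients of $Q_0$ on $I_i$ converge when $h\to0$, there is a fixed four dimensional space of pairs $(c_2,c_3)$ on which $(c_2,c_3)\mapsto\int l_z\,dz$ has a uniformly bounded inverse. We can therefore satisfy \eqref{target} by choosing first $c_2,c_3$ in this space, and then $c_1$ as a multiple of a fixed bump function. Odd $i$ are treated in the same way.

By \eqref{slow} and Lemma \ref{factor}, the $c_k$, their derivatives and $\|S^\sharp(z,z')\|$ are all $O(h^{-C_1\mu})$, with $C_1$ independent of $\mu,Z,b,J$. We fix $\mu\leq(1000C_1)^{-1}$, so that they are $O(\Gamma^{1/10})$. Finally $Q_i-Q_i^\sharp=O(\Gamma^{-9/10})$, on intervals of bounded length. Duhamel's formula gives $S=S^\sharp+O(\Gamma^{-7/10})$.
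\end{proof}

\begin{rem}
The matrix $S(T,0)$ is not the linearized Poincar\'e map of the orbit, which is hyperbolic. To compute that map one would have to use the same value of $s$ in \eqref{conj} for every $i$. It is Lemma \ref{period} that allows us to change $s$ by multiples of $\tau$.
\end{rem}

\subsection{The transport equations}
We now follow the usual construction for an elliptic orbit \cite{BL,Ra}, keeping track of the powers of $\Gamma$.

\begin{proof}[Proof of Proposition \ref{step}]
The eigenvalues of $\mc{E}$ are simple and lie on the unit circle. So $S(T,0)$ is conjugate, by a bounded symplectic matrix, to a rotation whose angles $\theta=(\theta_1,\theta_2,\theta_3)$ tend to those of $\mc{E}$. For small $h$,
\begin{equation}\label{nonres}
|e^{i\theta\cdot\alpha}-1|\geq1/C\qquad(\alpha\in\nn^3,\ 0<|\alpha|\leq3J).
\end{equation}
Let $\mc{M}(z)$ solve $(D_z+Q)\mc{M}=0$, where $\mc{M}(0)$ is a metaplectic operator which realizes this conjugacy. If $H_\alpha$ are the Hermite functions, then for some $\theta_0$, and with the appropriate sign convention for $\theta$,
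\[
\mc{M}(z+T)H_\alpha=e^{i(\theta_0+\theta\cdot\alpha)}\mc{M}(z)H_\alpha .
\]

Say that a function $\varphi(z)$, with values in the span of boundedly many $H_\alpha$, has \emph{size} $\Gamma^s$ if $\|\pl_z^k\varphi\|\leq C_k\Gamma^{s+k}$ on $[0,T]$ for all $k$. By Lemma \ref{ell}, conjugation by $\mc{M}$ turns $y_j$ and $D_j$ into linear forms in $(y,D_y)$, which multiply the size by at most $\Gamma$. It turns $D_z$ into $D_z-\mc{M}^{-1}Q\mc{M}$, which multiplies the size by at most $\Gamma^3$. Hence $\widetilde{\mc{R}}_j=\mc{M}^{-1}\mc{R}_j\mc{M}$ multiplies the size by at most $\Gamma^{3(j+2)/2}\leq\Gamma^{5j}$. It raises the Hermite degree by at most $j+2\leq3j$.

We look for
\[
\psi=\mc{M}\sum_{j=0}^Jh^{j/2}\varphi_j,\qquad E=1+h\sum_{j=0}^Jh^{j/2}e_j,
\]
where each $\mc{M}\varphi_j$ satisfies \eqref{twist}. Take $\varphi_0=\exp(ie_0\int_0^z\nu^{-1})H_0$, with $e_0\in[0,1]$ chosen so that \eqref{twist} holds. For $1\leq j\leq J$ we solve
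\begin{equation}\label{transport}
\Big(D_z-\frac{e_0}{\nu}\Big)\varphi_j=\frac{e_j}{\nu}\varphi_0+G_j,\qquad
G_j=\sum_{k=1}^{j-1}\frac{e_k}{\nu}\varphi_{j-k}-\sum_{k=1}^j\widetilde{\mc{R}}_k\varphi_{j-k}.
\end{equation}
We claim that this can be done with $|e_j|\leq C\Gamma^{10j-2}$, and with $\varphi_j$ of degree at most $3j$ and size $\Gamma^{10j}$.

If the claim holds for smaller indices, then $G_j$ has degree at most $3j$ and size $\Gamma^{10j-2}$, and $\mc{M}G_j$ satisfies \eqref{twist}. Divide \eqref{transport} by $\exp(ie_0\int_0^z\nu^{-1})$ and take the coefficient of $H_\alpha$. The result is a scalar equation $D_z\phi=\tilde\phi$, where both functions must be multiplied by $e^{-i\theta\cdot\alpha}$ when $z$ increases by $T$. For $\alpha\neq0$, \eqref{nonres} gives a solution with $|\phi|\leq CT\sup|\tilde\phi|$. For $\alpha=0$ we choose $e_j\in\mathbb{C}$ so that $\tilde\phi$ has mean zero, and obtain the same bound. Since $T\leq C\Gamma$, and derivatives of $\phi$ are given by the equation, the claim follows.

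As $h^{1/2}\Gamma^{10}=h^{2/5}$, we have $\|\psi(z)\|=1+o(1)$ and $|E-1|\leq2h$. Moreover
\begin{equation}\label{solved}
h\nu\Big(D_z+Q+\sum_{j=1}^{J+1}h^{j/2}\mc{R}_j\Big)\psi-(E-1)\psi=\mc{M}\tilde\varphi,
\end{equation}
where $\tilde\varphi$ has bounded Hermite degree and $\|\tilde\varphi(z)\|\leq Ch^{1+2J/5}$.

We return to the manifold. Let $\varphi$ have bounded degree. By \eqref{indep}, by \eqref{theta} and \eqref{conj} at $s=z=0$, and because each linear factor costs at most $\Gamma$, we have on every slice $z={\rm const}$
\begin{equation}\label{slice}
\big\||w-w_*|^k\,\mc{I}\mc{M}\varphi\big\|\leq C_k(h^{1/2}\Gamma)^k\|\varphi(z)\|\qquad(k\geq0).
\end{equation}
This bounds the contributions of $\tilde\varphi$ and of the remainder in \eqref{expand}.

For $z\in I_i$, Lemma \ref{period} lets us replace $\mc{U}(0,z)$ by $\mc{U}(i\tau,z)$ in \eqref{ansatz}, up to a constant phase. Write accordingly $\mc{I}\psi=\Theta u_i$. By \eqref{conj} and \eqref{r},
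\begin{equation}\label{conc}
\big\|(|\tx|+|w-w_*|)^ku_i\big\|_{L^2(dx\,dw)}\leq C_k(h^{1/2}\Gamma^2)^k\qquad(k\geq0).
\end{equation}
The function $V_i-q_i$ vanishes in a fixed neighbourhood of $\tx=0$, $w=w_*$. So \eqref{theta} and \eqref{conc} give
\begin{equation}\label{gate}
V_i\,\mc{I}\psi=\Theta(V_iu_i)=\Theta(q_iu_i)+O(h^\infty)=\mc{I}(h\nu Q_i\psi)+O(h^\infty),
\end{equation}
where the last step uses Lemma \ref{period} again.

Multiply $\mc{I}\psi$ by a cutoff to $|w-w_*|\leq h^{1/4}$. By \eqref{slice}, applied to $\psi$ and to its first derivatives, this produces errors $O(h^\infty)$. On the support of the cutoff, $V'$ vanishes and $V''$ is nonzero only over the intervals $I_i$, modulo $T$. Let $u$ be the sum of the resulting section over the $T/Z$ sheets of the cover. Then \eqref{expand}, \eqref{solved}, \eqref{slice} and \eqref{gate} give
\[
\|u\|\leq CT,\qquad\|(P_h-E)u\|\leq CTh^{1+2J/5}.
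\]
Since $P_h$ is symmetric, replacing $E$ by $\Re E$ does not increase the last norm.

Let $\Omega$ be the image in $M$ of $\{z\in I_1,\ |\tx|+|w-w_*|\leq h^{0.47}\}$. Its volume is $O(h^{1.41})$, and only one sheet contributes to $u$ on it. By \eqref{conc} and \eqref{theta}, we may cut $u_1$ off to this tube with an error $O(h^\infty)$. The lattice translates of the tube are disjoint, so $\|u\|_{L^2(\Omega)}\geq1/C$. It remains to normalize $u$, and to recall that $T=O(|\log h|)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\mu$ and $Z$ for which Propositions \ref{class} and \ref{step} hold. Let $\eps\in(0,1)$ be such that Proposition \ref{class}(ii) applies when $\|V-V_\flat\|_{C^2}\leq\eps$. Put $h_0=1$.

At stage $j\geq1$, apply Proposition \ref{step} with $b=(j-1)m$, $J=3j$ and $V'=\sum_{k<j}V''_k$. Choose the special value $h_j\leq h_{j-1}/2$ so small that the new potential satisfies
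\[
\|V_j''\|_{C^{j+1}}\leq2^{-j}\eps\,h_{j-1}^{\,j}.
\]
Let $E_j,u_j$ be the corresponding energy and section. The series $V=V_\flat+\sum_jV_j''$ converges in $C^\infty$, and (i) follows from Proposition \ref{class}. For this potential,
\[
\|(P_{h_j}-E_j)u_j\|\leq h_j^{\,j}+\sum_{k>j}\|V_k''\|_{L^\infty}\leq2h_j^{\,j},
\]
which proves (ii). \qed

\begin{rem}\label{exact}
The tori of guiding centres are closed symplectic surfaces in phase space. By Stokes' theorem no such surface exists when the magnetic field is exact, and in particular when it is zero. This is the point at which the construction fails for $h^2\Delta+V$.
\end{rem}

\section{Resonances and loss of derivatives}\label{secres}

In each end, with $r=|w|\geq5$, we have
\[
2P_h=-h^2(\pl_r^2+3r^{-1}\pl_r)+r^{-2}\Delta_{\Sigma,h},
\]
where $\Delta_{\Sigma,h}\geq0$ is a semiclassical magnetic Laplacian on $\Sigma$ that does not depend on $r$. Let $\vartheta(r)$ be smooth, equal to $0$ for $r\leq6$ and to $1/10$ for $r\geq r_1$, with $0\leq r\vartheta'\leq1/10$. Let $P_\vartheta$ be obtained from $P_h$ by substituting $re^{i\vartheta(r)}$ for $r$.

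We use two standard facts about complex scaling at fixed $h$; see \cite[Chapter 4]{DZ} and \cite{WZ}. For exact cones they follow by expanding in eigenfunctions of $\Delta_{\Sigma,h}$. First, the resonances in $|\la-1|\leq1/20$, that is the poles of the continued cutoff resolvent, are the eigenvalues of $P_\vartheta$. Second, for $\Im\la>0$ in this disc, the resolvents of $P_h$ and $P_\vartheta$ agree between sections supported in $|w|\leq6$.

Part (i) of Theorem \ref{cons} follows from the method of Tang and Zworski \cite{TZ}. Their theorem is stated for Euclidean ends, so we give the argument.

\begin{lem}\label{apriori}
Fix $k\geq1$. If $h$ is small, $|\la-1|\leq10^{-3}$ and $\la$ is at distance at least $h^k$ from the resonances, then $\|(P_\vartheta-\la)^{-1}\|\leq\exp(h^{-5})$.
\end{lem}

\begin{proof}
Write $\|u\|_1^2=\|u\|^2+\|h\nabla u\|^2$. The radial and angular kinetic terms of $P_\vartheta$ have coefficients with argument in $[-2/5,0]$, equal to $-1/5$ for $r\geq r_1$. The lower order terms contribute $O(h)\|u\|_1^2$ to its quadratic form. Let $\beta(r)$ increase smoothly from $0$ for $r\leq r_1$ to $\pi/2+1/10$ for $r\geq2r_1$. For $|\la-1|\leq1/20$, integration by parts gives
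\begin{equation}\label{coerc}
\Re\langle e^{i\beta}(P_\vartheta-\la)u,u\rangle\geq c\|u\|_1^2-C\|u\|^2_{L^2(|w|\leq2r_1)}.
\end{equation}
Cut $\{|w|\leq2r_1\}$ into $O(h^{-4})$ cells whose diameter is a small multiple of $h$, and trivialize the bundle on each cell with $\mc{A}$ bounded. Let $\pi_h$ be the orthogonal projection onto the sections which are constant on each cell and zero elsewhere. By Poincar\'e's inequality, the last norm in \eqref{coerc} may be replaced by $\|\pi_hu\|$, with a smaller $c$. By the Lax--Milgram lemma, $B(\la)=P_\vartheta-\la+Ce^{-i\beta}\pi_h$ then has a uniformly bounded inverse.

We have $P_\vartheta-\la=(I-K(\la))B(\la)$, where $K=Ce^{-i\beta}\pi_hB^{-1}$ is holomorphic, uniformly bounded and of rank $O(h^{-4})$. Its determinant $d(\la)=\det(I-K(\la))$ satisfies
\[
|d(\la)|\leq e^{Ch^{-4}},\qquad\|(P_\vartheta-\la)^{-1}\|\leq e^{Ch^{-4}}/|d(\la)| .
\]
At $\la_0=1+10^{-3}i$ we have $-\Im\langle(P_\vartheta-\la_0)u,u\rangle\geq10^{-3}\|u\|^2-Ch\|u\|_1^2$. Together with \eqref{coerc}, this bounds $(P_\vartheta-\la_0)^{-1}$ uniformly. So $(I-K(\la_0))^{-1}=I+Ce^{-i\beta}\pi_h(P_\vartheta-\la_0)^{-1}$ is bounded, and $|d(\la_0)|\geq e^{-Ch^{-4}}$. By Jensen's formula $d$ has $O(h^{-4})$ zeros in $|\la-\la_0|\leq1/50$. Dividing them out and using Harnack's inequality, we get $|d(\la)|\geq\exp(-Ckh^{-4}|\log h|)$ for the $\la$ in the statement.
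\end{proof}

\begin{proof}[Proof of Theorem \ref{cons}]
(i) Fix $k$, and suppose that there is no resonance within $2h^k$ of $E=E_h$. Let $f=(P_h-E)u_h=(P_\vartheta-E)u_h$, and put $s=h^{k+3}$, $s'=h^{k+8}$. The function
\[
\phi(\la)=\langle(P_\vartheta-\la)^{-1}f,u_h\rangle\,\exp\Big(-\frac{(\la-E)^2}{s^2}-\frac{i(\la-E)}{s'}\Big)
\]
is holomorphic on the rectangle $|\Re\la-E|\leq h^k/2$, $-s\leq\Im\la\leq s'$, and $\phi(E)=1$. On the top side $|\phi|\leq e^2\|f\|/s'$, because $P_h$ is self-adjoint. The exponential factor is at most $\exp(1-h^{-5})$ on the bottom side, and at most $\exp(2-h^{-6}/4)$ on the vertical sides. So $|\phi|\leq e^2\|f\|$ on these sides, by Lemma \ref{apriori}. The maximum principle gives $1\leq e^2h^{-k-8}\|f\|$. This is false for small $h$ in our sequence.

(ii) By the spectral theorem, $v_h(t)=e^{itE_h/h^2}u_h+O(h^\infty)$ in $L^2$, uniformly for $0\leq t\leq1$. This gives the first assertion. By H\"older's inequality on $\Omega_h$,
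\[
\|\chi v_h(t)\|_{L^q}\geq h^{-\frac75(\frac12-\frac1q)}\|\chi v_h(t)\|_{L^2(\Omega_h)}
\geq\demi|\log h|^{-2}\,h^{-\frac75(\frac12-\frac1q)},
\]
and the second assertion follows since $7/5>4/3$.
\end{proof}

\begin{thebibliography}{HSTZ}

\bibitem[BL]{BL} V.M. Babi\v c, V.F. Lazutkin, \emph{Eigenfunctions concentrated near a closed geodesic}, Topics in Math. Phys. 2 (1968), 9--18.

\bibitem[BDB]{BDB} F. Bonechi, S. De Bi\`evre, \emph{Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus}, Comm. Math. Phys. 211 (2000).

\bibitem[BD]{BD} J. Bourgain, S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018), 825--867.

\bibitem[BGH]{BGH} N. Burq, C. Guillarmou, A. Hassell, \emph{Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. 20 (2010), 627--656.

\bibitem[BP]{BP} L. Butler, G. Paternain, \emph{Magnetic flows on Sol-manifolds: dynamical and symplectic aspects}, Comm. Math. Phys. 284 (2008).

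\bibitem[Co]{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. 202 (2025), 265--307.

\bibitem[Cu]{Cu} T. Cunningham, \emph{Microlocal analysis and spectral gap for complex hyperbolic manifolds}, arXiv:2609.28853.

\bibitem[DN]{DN} R. Devaney, Z. Nitecki, \emph{Shift automorphisms in the H\'enon mapping}, Comm. Math. Phys. 67 (1979).

\bibitem[Dy]{Dy} S. Dyatlov, \emph{An introduction to fractal uncertainty principle}, J. Math. Phys. 60 (2019).

\bibitem[DZ]{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical theory of scattering resonances}, Grad. Stud. Math. 200, AMS, 2019.

\bibitem[FND]{FND} F. Faure, S. Nonnenmacher, S. De Bi\`evre, \emph{Scarred eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. 239 (2003).

\bibitem[HB]{HB} J.H. Hannay, M.V. Berry, \emph{Quantization of linear maps on a torus: Fresnel diffraction by a periodic grating}, Physica D 1 (1980).

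\bibitem[HSTZ]{HSTZ} X. Huang, C.D. Sogge, Z. Tao, Z. Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.

\bibitem[KH]{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem[Ke]{Ke} D. Kelmer, \emph{Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms}, Comm. Math. Phys. 276 (2007).

\bibitem[NZ]{NZ} S. Nonnenmacher, M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009), 149--233.

\bibitem[Ra]{Ra} J.V. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. 51 (1976).

\bibitem[TZ]{TZ} S.-H. Tang, M. Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. 5 (1998), 261--272.

\bibitem[Tao]{Tao} Z. Tao, \emph{Spectral gap for surfaces of infinite volume with negative curvature}, preprint, 2024.

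\bibitem[Va]{Va} L. Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, Anal. PDE 17 (2024).

\bibitem[WZ]{WZ} J. Wunsch, M. Zworski, \emph{Distribution of resonances for asymptotically Euclidean manifolds}, J. Differential Geom. 55 (2000).

\bibitem[Zh]{Zh} Z. Zhang, \emph{Strichartz and spectral projection estimates on asymptotically conic manifolds}, arXiv:2605.07629.

\bibitem[Zw]{Zw} M. Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. 7 (2017), 1--85.

\end{thebibliography}
\end{document}
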